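\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title[Local circular law for block band matrices]{The local circular law at the optimal scale for block band matrices with slowly growing bandwidth}
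\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a block tridiagonal matrix with $n$ diagonal blocks of size $\ell$, and let $N=n\ell$. Its nonzero entries are i.i.d.\ complex variables with mean $0$, variance $(3\ell)^{-1}$, a bounded density and finite moments. We prove that the circular law holds in the bulk on every scale $r\ge N^{-1/2+\epsilon}$ as soon as $n$ and $\ell$ tend to infinity, with no relation between them. The exponent $1/2$ is optimal. We also prove that the mean eigenvalue density converges to $1/\pi$ uniformly in the bulk. For general entries and slowly growing bandwidth, only the global law was known.
\end{abstract}

\maketitle

\section{Introduction}

For an $N\times N$ matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_N$, write $\mu_A=\frac1N\sum_i\delta_{\lambda_i}$. If the entries are i.i.d.\ with mean $0$ and variance $1/N$, then $\mu_A$ tends to the uniform law on the unit disk \cite{TV10}. Thus a fixed disk of radius $r$ in the bulk contains about $Nr^2$ eigenvalues. A \emph{local} circular law makes the same assertion for shrinking disks. It is known down to $r=N^{-1/2+\epsilon}$ for i.i.d.\ matrices \cite{BYY,TV15} and for matrices whose variances are all comparable to $1/N$ \cite{AEK}.

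For band matrices even the global law is recent. It was obtained in \cite{JJLO} for bandwidths at least $N^{1-c}$. Han \cite{Han25} reached arbitrarily slowly growing bandwidth for the block tridiagonal model, and then for periodic models \cite{Han26}, where discrete entries are also treated at bandwidth $\gg\log N$. Han and Song \cite{HS} proved the circular law for all doubly stochastic profiles with vanishing variances, under a weak continuity condition on the entries.

These proofs find the limit of $N^{-1}\log|\det(A-z)|$. To see a disk of radius $r$ in this way, one needs that quantity to precision $o(r^2)$. At bandwidth $\ell$ one expects corrections of order $1/\ell$, so for slowly growing $\ell$ this approach cannot be expected to reach any scale $N^{-c}$. We show that the circular law nevertheless holds on all scales $r\ge N^{-1/2+\epsilon}$, in the localized regime $\ell\ll\sqrt N$ as well as in the critical and delocalized regimes.

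\subsection{Models and main results}

We study the model of \cite{Han25},
\begin{equation}\label{model}
T=\begin{bmatrix}
A_1&B_1&&\\ C_2&A_2&\ddots&\\ &\ddots&\ddots&B_{n-1}\\ &&C_n&A_n
\end{bmatrix},\qquad N=n\ell,
\end{equation}
where the blocks are $\ell\times\ell$ and their entries are independent copies of $(3\ell)^{-1/2}\zeta$. Let $\DD(z,r)$ be the disk with center $z$ and radius $r$.

\begin{theorem}\label{main}
Let $\zeta$ have a bounded density on $\CC$, with $\E\zeta=0$, $\E|\zeta|^2=1$ and all moments finite. For all $\kappa,\epsilon,\delta,D>0$ there is $n_0$ such that the following holds whenever $\min(n,\ell)\ge n_0$.
\begin{enumerate}
\item[(i)] On $\DD(0,1-\kappa)$ the measure $\E\mu_T$ has a density $\varrho$, and $|\pi\varrho-1|\le\delta$.
\item[(ii)] With probability at least $1-N^{-D}$, simultaneously for all disks $\DD(z,r)\subset\DD(0,1-\kappa)$ with $r\ge N^{-1/2+\epsilon}$,
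\[
\big|\#\{i:\lambda_i(T)\in\DD(z,r)\}-Nr^2\big|\le\delta Nr^2 .
\]
\end{enumerate}
\end{theorem}

For fixed $r$, part (ii) and the Borel--Cantelli lemma give the almost sure circular law whenever $\ell=\ell_n\to\infty$. For our class of entries this is the conclusion of \cite[Theorem 1.1]{Han25}, without its hypothesis $n\ge\ell^d$.

\begin{remark}[Optimality]
Part (ii) is false for $\delta<1$ if $Nr^2\le1/2$, so the exponent $1/2$ cannot be improved. Some continuity of $\zeta$ is also necessary. If $\zeta$ has an atom of mass $p$, each block row independently contains two equal rows with probability at least $p^{6\ell}$. For $\ell=o(\log N)$ the kernel of $T$ then has dimension $N^{1-o(1)}$, and (ii) fails at the origin.
\end{remark}

\begin{remark}[What is not covered]
The global law of \cite{Han25} allows real entries, and complex entries of which only one component has a density. Our proof needs a density on $\CC$. We do not treat the spectral edge, and we do not remove the factor $N^\epsilon$.
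\end{remark}

For Gaussian block band matrices, Han \cite{Han26b} has recently obtained Poisson and Ginibre local statistics, together with decay of the Green function on the scale of $\ell$ blocks. We claim no priority for the Gaussian case of part (i) or of Proposition \ref{decay} below. For i.i.d.\ matrices with general entries, nearly optimal upper bounds on the expected number of eigenvalues in very small disks appear in \cite{EJ}.

\subsection{A brief outline of the proof}

Suppose first that $\zeta$ has a Gaussian component. Give each block its own spectral parameter $z_k$, and let $F=\E\log|\det|^2$. Then $\pi N\varrho=\sum_{j,k}\partial_{z_j}\partial_{\bar z_k}F$. The key observation is that each block row contains an $\ell\times\ell$ Gaussian matrix on which the determinant does not depend, although its derivatives in the earlier blocks do. Averaging over these matrices shows that the terms of the sum decay exponentially in $|j-k|$, at a rate independent of $\ell$. It follows that $\varrho$ is asymptotically equicontinuous, and the global law identifies its limit. The same Gaussian matrices give localization on the scale of $\ell$ blocks. Fluctuations are controlled by the Cauchy--Schwarz inequality for the complex Hessian of $F$. Finally we remove the Gaussian component by matching many moments.

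Several ingredients are borrowed. Cutting the chain into short segments and exposing it block by block follows \cite{Han25}. Gaussian components and moment matching are standard in universality proofs \cite{ESY,TV15}. The Kac--Rice calculation of Section \ref{sec:gin} is in the spirit of \cite{EK,MO}. Deducing localization from a lower bound on fluctuations is an idea of Schenker \cite{Sch}, which Drogin \cite{Dro} brought to the sharp scale for Hermitian matrices. We also use fractional moments \cite{AM} and the test projections of \cite{RV}.

\medskip\noindent\textbf{Logical dependence of the proof.}
Section \ref{sec:main} derives Theorem \ref{main} from Theorem \ref{short} and Propositions \ref{decay} and \ref{regular}. Section \ref{sec:gin} treats one Gaussian block, and Section \ref{sec:ref} treats entries with a Gaussian component. Section \ref{sec:comp} proves the three inputs for general $\zeta$. From the band matrix literature we use only the following case of \cite[Theorem 1.1]{Han25}: for standard complex Gaussian $\zeta$ and $n=\ell\to\infty$, the measure $\mu_T$ converges almost surely to the circular law.

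\section{Proof of the local circular law: main structure of the argument}\label{sec:main}

Throughout, $\ell$ is large, and blocks with indices outside $[1,n]$ are omitted from formulas. An event holds \emph{w.o.p.}\ if its probability is at least $1-C_D\ell^{-D}$ for every $D$. We will use a second variable $\zeta'$ that satisfies the hypotheses of Theorem \ref{main}. A matrix \eqref{model} is \emph{admissible} if its entries are independent and each is built from $\zeta$ or from $\zeta'$. Constants may depend on $\kappa$, on the two laws and on other fixed parameters. The exponent in a bound $\ell^C$ never depends on $\zeta'$. We decrease $\kappa$ when needed.

\subsection{Linear algebra results}

Put $M=M(z)=T-z$ and $X(z)=\log|\det M(z)|^2$. For a test function $f$,
\begin{equation}\label{girko}
\cL:=\sum_if(\lambda_i)=\frac1{4\pi}\int\Delta f(z)X(z)\,d^2z .
\end{equation}
A superscript $I$ denotes restriction to an interval $I$ of blocks, and $G^I=(M^I)^{-1}$. For $a<j$ in $I$,
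\begin{equation}\label{factor}
G^I_{aj}=-G^I_{aa}B_aG^{I\cap(a,\infty)}_{a+1,j}=-G^{I\cap(-\infty,j)}_{a,j-1}B_{j-1}G^I_{jj},
\end{equation}
and the transposed identities hold for $G^I_{ja}$. The left and right Schur complements are defined by
\[
S_k=A_k-z-C_kQ_k,\quad Q_k=S_{k-1}^{-1}B_{k-1},\qquad
S_k^+=A_k-z-B_kQ_k^+,\quad Q_k^+=(S_{k+1}^+)^{-1}C_{k+1}.
\]
Thus $\det M=\prod_k\det S_k$. Let $M_k=[C_k,A_k-z,B_k]$ be block row $k$. Eliminating the blocks at distance at least two from $k$ reduces the other rows to
\[
Y_k=\begin{bmatrix}S_{k-1}&B_{k-1}&0\\0&C_{k+1}&S_{k+1}^+\end{bmatrix},\qquad
\ker Y_k=\{(-Q_kx,\,x,\,-Q_k^+x):x\in\CC^\ell\}.
\]
Let $W=W_k$ be an isometry from $\CC^\ell$ onto this kernel, with blocks $W^-,W^0,W^+$. Then
\begin{equation}\label{local}
\det M=\det(M_kW_k)\times(\text{a factor that does not depend on }M_k).
\end{equation}

\subsection{Singular value and operator norm bounds}

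The facts in this subsection hold for admissible matrices. The norm of a block has bounded moments and is at most $C$ w.o.p. For deterministic $Y$, each entry of $(A_k-Y)^{-1}$ has the form $1/(a-y)$, where $a$ is an entry of $A_k$ and $y$ is independent of $a$. Hence
\begin{equation}\label{apriori}
\E\|(A_k-Y)^{-1}\|\le\ell^C,\qquad\text{and so}\qquad\E\|G^I_{kk}\|\le\ell^C .
\end{equation}
In particular $\log|\det S_k|$ has $L^p$ norm $O(\ell^C)$ for every fixed $p$.

The characteristic function $\widehat\zeta$ of $\zeta$ or $\zeta'$ satisfies
\begin{equation}\label{char}
\widehat\zeta\in L^2(\CC),\qquad|\widehat\zeta(\theta)|\le e^{-c\min(|\theta|^2,1)}.
\end{equation}
Thus $\int|\widehat\zeta|^q\le C/q$ for $q\ge2$. It follows that $\sum a_j\zeta_j$ has density at most $C$ for every unit vector $a$. This is clear if some $|a_j|^2\ge\frac12$. Otherwise use Fourier inversion and H\"older's inequality with exponents $|a_j|^{-2}$.

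Suppose $y\in\CC^\ell$ has independent coordinates with densities at most $C\ell$, and $P$ is an orthogonal projection of rank $d\ge\eta\ell$. Then
\begin{equation}\label{smallball}
\sup_w\PP(\|Py-w\|\le s)\le(C_\eta s)^{2d}.
\end{equation}
Indeed, by Cauchy--Binet some principal $d\times d$ minor of $P$ is at least $2^{-\ell}$, and we condition on the remaining coordinates.

\begin{lemma}\label{cond}
\textup{(a)} For each $\eta>0$ there is $c>0$ such that, for any deterministic $Y$, w.o.p.\ $A_k+Y$ has at most $\eta\ell$ singular values below $c$. In particular this applies to $S_k$ and $S_k^+$.

\textup{(b)} Let $S$ be a deterministic $m\times m$ matrix, $m\le2\ell$, with at most $\ell/2$ singular values below $c$. Let $B$ be an $m\times\ell'$ matrix of admissible entries, $\ell-3\le\ell'\le\ell$. Then w.o.p.\ $s_{\min}([S,B])\ge c'$.
\end{lemma}

\begin{proof}
(a) Delete $\lceil\eta\ell/2\rceil$ rows. By \eqref{smallball}, w.o.p.\ each remaining row has distance at least $c_\eta$ from the span of the others. The negative second moment identity \cite[Lemma A.4]{TV10} gives $\sum s_i^{-2}\le\ell/c_\eta^2$ for the remaining matrix. Interlacing finishes the proof.

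(b) A unit vector $a$ with $\|a^*S\|\le c'$ lies within $c'/c$ of a fixed subspace of dimension at most $\ell/2$. The unit sphere of that subspace has an $s$-net of size $(C/s)^\ell$. At each point of the net, $\PP(\|a^*B\|\le Cs)\le(C's)^{2\ell'}$ by \eqref{smallball}. Take a union bound with $s$ small and use $\|B\|\le C$.
\end{proof}

\subsection{Decomposition into short chains}

Fix a smooth nonzero $\varphi\ge0$ supported in the unit disk. From now on $f=\varphi((\cdot-z_0)/r)$ with $|z_0|\le1-\kappa$. The next three results concern the matrix $T$ of Theorem \ref{main}.

\begin{theorem}\label{short}
Fix $A\ge1$ and $p\ge2$. Let $n\le\ell^3$ and $\ell^{-A}\le r\le\ell^{-1/3}$. Uniformly as $\min(n,\ell)\to\infty$,
\[
\E\cL=(1+o(1))\frac N\pi\int f,\qquad\|\cL-\E\cL\|_{L^p}\le C\Big(\log\ell+\frac n\ell+nr\Big).
\]
\end{theorem}

\begin{proposition}\label{decay}
There is an absolute constant $s>0$ with the following property. Fix $\eta\in(0,1]$. For all $n$, all $|z|\le1-\kappa$, all intervals $I\ni a,j$ and $I'\ni a',j'$ with $|a-a'|,|j-j'|\le2$,
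\[
\E\big(\|G^I_{aj}\|\,\|G^{I'}_{j'a'}\|\big)^s\le\ell^C\exp\big(-c|a-j|/\ell^{1+\eta}\big).
\]
\end{proposition}

\begin{proposition}\label{regular}
There is $C_*$ such that, for all $n$, the density of $\E\mu_T$ on $\DD(0,1-\kappa)$ exists and equals $\varrho_1+\varrho_2$, where $|\varrho_1(z)-\varrho_1(w)|\le\ell^{C_*}|z-w|^{1/2}$ and $|\varrho_2|\le1/\ell$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
If $n\ge2m$, split $[1,n]$ into consecutive intervals $J_1,\dots,J_q$, $q\ge2$, with lengths in $[m,2m]$. For $k\in J_u$, $u\ge3$, let $S_k'$ be the Schur complement of the chain that starts at $a=\min J_{u-1}$. By the resolvent identity,
\[
S_k-S_k'=C_k\,G^{[a,k-1]}_{k-1,a}\,C_a\,G^{[1,k-1]}_{a-1,k-1}\,B_{k-1}.
\]
Proposition \ref{decay} and \eqref{apriori} show that $\|S_k^{-1}S_k'-1\|\le\ell^Ce^{-cm/\ell^{1+\eta}}$ outside an event whose probability obeys a bound of the same form. On that event we use the $L^2$ bounds on the logarithms. Summing over $k$ and using \eqref{girko} gives
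\begin{equation}\label{glue}
\E\Big|\cL-\sum_{u=2}^q\cL^{J_{u-1}\cup J_u}+\sum_{u=2}^{q-1}\cL^{J_u}\Big|\le n\ell^Ce^{-cm/\ell^{1+\eta}}.
\end{equation}

(i) Take $r=\ell^{-2C_*-2}$. We claim that $\E\cL=(1+o(1))\frac N\pi\int f$ for all large $n$. For $n\le\ell^3$ this is Theorem \ref{short}. For larger $n$, apply that theorem to each term of \eqref{glue}, with $m=\ell^2$ and $\eta=\frac12$. By Proposition \ref{regular}, $\varrho$ oscillates by $O(1/\ell)$ on the support of $f$. This proves (i).

(ii) We may assume $\epsilon<\frac1{10}$. Choose $r$ with $Nr^2=N^\epsilon$. We claim that for any fixed $\delta',D'>0$,
\begin{equation}\label{onedisk}
\PP(|\cL-\E\cL|>\delta'N^\epsilon)\le N^{-D'}.
\end{equation}
If $n\le\ell N^{\epsilon/4}$, then $N\le\ell^3$. Theorem \ref{short} gives $\|\cL-\E\cL\|_{L^p}\le CN^{5\epsilon/8}$, and Markov's inequality proves the claim.

Otherwise put $\gamma=\epsilon/40$ and $m=\lceil\ell N^\gamma\rceil$, and use \eqref{glue} with $\eta=\gamma/2$. The error is smaller than any power of $N$. Each term $\cL^I$ in \eqref{glue} satisfies $\|\cL^I\|_{L^p}\le CN^{3\epsilon/4+\gamma}$. For $\ell\le N^\gamma$ this holds because $T^I$ has size $O(N^{3\gamma})$. For $\ell>N^\gamma$ it follows from Theorem \ref{short} with $A=1/\gamma$, since $m\ell r^2=(m/n)N^\epsilon$. Taking $p$ large, we may therefore truncate every term at $N^{4\epsilon/5}$, at negligible cost in probability and in mean. The terms form three families of independent nonnegative variables, and each family has total mean $O(N^\epsilon)$ by (i). Bernstein's inequality gives \eqref{onedisk}.

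Since $\cL$ is $CN/r$-Lipschitz in $z_0$, a union bound over a grid makes \eqref{onedisk} simultaneous in $z_0$. The number of eigenvalues in $\DD(z,R)$, multiplied by $\int f$, lies between the integrals of $\cL$ over $z_0\in\DD(z,R-r)$ and over $z_0\in\DD(z,R+r)$. If $R\ge N^{-1/2+\epsilon}$ then $r/R\to0$, so (ii) follows from (i).
\end{proof}

\section{The log determinant of one Gaussian block}\label{sec:gin}

Fix $\tau\in(0,1)$. Let $H$ be $\ell\times\ell$ with independent circular Gaussian entries of variance $\sigma^2=\tau/\ell$. For deterministic $\Sigma$ define
\[
\mathsf F(\Sigma)=\E\log|\det(\Sigma+H)|^2,\qquad
\Lambda(\Sigma)=\max_{R\ge0}\big\{\log\det(R+\Sigma^*\Sigma)-R/\sigma^2\big\}.
\]
Let $K_\Sigma(V)=\partial_h\partial_{\bar h}\mathsf F(\Sigma+hV)|_{h=0}$ be the complex Hessian of $\mathsf F$.

Put $g(R)=\ell^{-1}\tr(R+\Sigma^*\Sigma)^{-1}$. The maximizer is $R_*=\inf\{R>0:1/g(R)\ge\tau\}\le\tau$. By Cauchy--Schwarz, $(1/g)'\ge1$. Hence $R_*$ is $1$-Lipschitz in $\tau$. For fixed $\eta>0$, it also follows that $\max(R_*,\eta)$ is Lipschitz in $\Sigma$ for the operator norm, and that it changes by $O(1/\ell)$ under perturbations of bounded rank.

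\begin{lemma}\label{gin}
The following hold uniformly in $\Sigma$.
\begin{enumerate}
\item[(a)] $\PP\big(\big|\log|\det(\Sigma+H)|^2-\Lambda(\Sigma)\big|>\lambda\big)\le C\ell^3e^{-\lambda/2}$, so $\mathsf F=\Lambda+O(\log\ell)$. The function $\Lambda$ is $C\sqrt\ell$-Lipschitz for $\|\cdot\|_\HS$, and $\Lambda(\Sigma)=\log\det(1+\Sigma^*\Sigma)+O(\ell)$.
\item[(b)] $\ell^{-1}\sigma^2\sum_{i,j}K_\Sigma(e_ie_j^*)=R_*/\tau+o(1)$.
\item[(c)] If $\|\Sigma\|\le C$ and $R_*\ge c$, then with $P=(R_*+\Sigma\Sigma^*)^{-1}$ and $\tilde P=(R_*+\Sigma^*\Sigma)^{-1}$,
\[
K_\Sigma(V)=R_*\tr(V^*PV\tilde P)+\frac{|\tr(\Sigma^*PV\tilde P)|^2}{\tr\tilde P^2}+o(\|V\|_\HS^2).
\]
In particular $K_\Sigma(V)\asymp\|V\|_\HS^2$. For two such matrices, $|K_\Sigma(V)-K_{\Sigma'}(V)|\le(C\|\Sigma-\Sigma'\|+o(1))\|V\|_\HS^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The squared gradient of $\Lambda$ is at most $4\ell g(R_*)\le4\ell/\tau$. The last assertion of (a) follows from $R_*\le1$ and from testing $R=1$. For the tail bound and for (c), rescale so that $\sigma=1$, and write $\psi(R)=\log\det(R+\Sigma^*\Sigma)-R$. Expanding in minors gives, in any dimension,
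\begin{equation}\label{second}
\E|\det(\Sigma+H)|^2=\int_0^\infty e^{-R}\det(R+\Sigma^*\Sigma)\,dR .
\end{equation}

(a) Since $\psi'\le-\frac12$ on $[2\ell,\infty)$, the right side of \eqref{second} is at most $C\ell e^\Lambda$. This gives the upper tail. For the lower tail put $Z=\Sigma+H$ and take $\eta\le1$. Write the inverse determinant as a Gaussian integral in $x$, average over $H$, and substitute $y=x/(1+\|x\|^2)^{1/2}$:
\[
\E\det(Z^*Z+\eta)^{-1}=\pi^{-\ell}\int_{\|y\|<1}(1+\|x\|^2)e^{-\eta\|x\|^2}e^{-\|\Sigma y\|^2}dy\le\eta^{-1}e^{-\Lambda}.
\]
The last step uses $1\le e^{R_*(1-\|y\|^2)}$. Bounding the distances between rows gives $\PP(s_{\min}(Z)^2<\ell\eta)\le\ell^3\eta$. Outside this event, $\det(Z^*Z+\eta)\le e|\det Z|^2$. Take $\eta=e^{-\lambda/2}$ and apply Markov's inequality.

(b) By the heat equation, the left side is $\ell^{-1}\tau\partial_\tau\mathsf F$. The function $\mathsf F$ is convex in $\log\tau$, being a circular mean of a subharmonic function. Also $\ell^{-1}\tau\partial_\tau\Lambda=R_*/\tau$ is locally Lipschitz in $\tau$. Compare difference quotients with step $\ell^{-1/2}$ and use (a).

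(c) The number $K_\Sigma(V)/\pi$ is the mean density at $h=0$ of the solutions $(h,[v])$ of $(\Sigma+H+hV)v=0$. The Kac--Rice formula gives
\[
K_\Sigma(V)=\int e^{-\|\Sigma v\|^2}\,\E\big|\det[Vv,(\Sigma+H)|_{v^\perp}]\big|^2dv,
\]
where $dv$ is the uniform measure of mass $1/(\ell-1)!$ on the unit sphere. Apply \eqref{second} in dimension $\ell-1$. Put $\Sigma_v=\Sigma|_{v^\perp}$, and let $P_R,\tilde P_R$ be the two resolvents at $R$. The resulting polynomial in $R$ has nonnegative coefficients and equals
\[
\det(R+\Sigma_v^*\Sigma_v)\;R\,v^*V^*(R+\Sigma_v\Sigma_v^*)^{-1}Vv .
\]
Here $\det(R+\Sigma_v^*\Sigma_v)=\det(R+\Sigma^*\Sigma)\,v^*\tilde P_Rv$ and $\Sigma_v\Sigma_v^*=\Sigma\Sigma^*-\Sigma vv^*\Sigma^*$. The Sherman--Morrison formula yields
\begin{equation}\label{kacrice}
K_\Sigma(V)=\iint e^{\psi(R)-\|\Sigma v\|^2}\Big[R(v^*\tilde P_Rv)(v^*V^*P_RVv)+|v^*\Sigma^*P_RVv|^2\Big]dR\,dv .
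\end{equation}

We may take $\Sigma$ diagonal. After rescaling, $R_*\asymp\ell$, the eigenvalues $h_\alpha$ of $\tilde P$ are $\asymp1/\ell$ and sum to $1$, and $b:=\tr\tilde P^2=-\psi''(R_*)\asymp1/\ell$. The bracket is at most $2\|V\|^2/R$, and for $R\le1$ the polynomial is bounded by its value at $1$. By concavity of $\psi$, the range $|R-R_*|>\ell^{2/3}$ is therefore negligible. On the remaining range the diagonal resolvents change by factors $1+o(1)$, and $\int e^\psi=(1+o(1))e^{\psi(R_*)}(2\pi/b)^{1/2}$.

After averaging over the phases of $v$, we only need the integrals
\[
\int e^{-\|\Sigma v\|^2}|v_\alpha|^2|v_\beta|^2dv=e^{-\psi(R_*)}(1+\delta_{\alpha\beta})h_\alpha h_\beta\,q_{\alpha\beta}(1).
\]
Here $q_{\alpha\beta}$ is the density of $\sum_\gamma h_\gamma E_\gamma+h_\alpha E'+h_\beta E''$, with independent standard exponential variables. The local central limit theorem gives $q_{\alpha\beta}(1)=(1+o(1))(2\pi b)^{-1/2}$. Insert this in \eqref{kacrice}. The terms containing $\delta_{\alpha\beta}$, and the off-diagonal entries of $\Sigma^*PV$, contribute $O(\ell^{-2}\|V\|_\HS^2)$. The other terms have absolute sum $O(\ell^{-1}\|V\|_\HS^2)$ and give the two displayed expressions. Undoing the rescaling proves (c).
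\end{proof}

\section{Entries with a Gaussian component}\label{sec:ref}

In this section $n\le\ell^3$ and, unless stated otherwise, the entries are built from a centered variable of variance one of the form
\begin{equation}\label{refl}
\zeta'=\xi+\sqrt t\,g,\qquad\xi=\xi_0+\sqrt t\,g'.
\end{equation}
Here $t>0$ is fixed, $\xi_0$ is bounded, $g,g'$ are standard complex Gaussians, and the three are independent. The convolution of a compactly supported law with a Gaussian satisfies a Poincar\'e inequality \cite{BGMZ}, so $\xi$ and $\zeta'$ do. Bounds containing $\ell^{-D}$ hold for every fixed $D$.

Write $M_k=M_k^0+H_k$, where $H_k$ comes from $g$. Its entries have variance $\sigma^2=\tau/\ell$ with $\tau=t/3$. Put $\Sigma_k=M_k^0W_k$. Let $\cF_k$ be generated by $(M_j^0,H_j)_{j\le k}$. We allow block $k$ to carry its own spectral parameter $z_k$, and we write $F=\E\log|\det M|^2$.

\subsection{The complex Hessian}

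For a matrix $V$ supported in the band, let $\chi(V)=\tr(V\adj M)$ be the derivative of $\det M$ in direction $V$. Write $\chi_k(\Xi)$ if $V$ consists of a single block $\Xi$ in position $(k,k)$. Let $I_k$ be the identity in that position, and let $E_e$ be the matrix unit of an entry $e$.

Let $\Pi=\pi\delta_0(\det M)\,\PP$ be the positive measure on $\{\det M=0\}$ given by the coarea formula. By the Poincar\'e--Lelong formula, the complex Hessian of $F$ under translations of $M$ is
\[
K(V,V')=\Pi\big[\chi(V)\overline{\chi(V')}\big],\qquad K(V):=K(V,V).
\]
In particular the mean eigenvalue density satisfies $\pi N\varrho=K(I)=\sum_{j,k}K(I_j,I_k)$.

The same construction applies after conditioning on a set $\mathcal B$ of the independent variables that excludes some $H_k$. The directions may then depend on $\mathcal B$, and $\Pi=\E\,\Pi_{\mathcal B}$ by Fubini's theorem. We write $\Pi_k$ and $\cK_k$ when we condition on everything except $H_k$.

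The determinant is affine in the Gaussian part $x$ of a single entry $e$. Integrating over $x$ first evaluates its density at the root. So for any event $\mathcal A$,
\begin{equation}\label{oneentry}
\Pi\big[|\chi(E_e)|^2;\mathcal A\big]\le C\ell\,\PP\big(\mathcal A\text{ holds for some value }|x|\le1\big)+e^{-c\ell}.
\end{equation}
In the same way $K(E_e)\le C\ell$, and $\cK_k(E_e)\le C\ell$ if $e$ lies in block row $k$.

Let $V$ be a direction that does not depend on $H_k$, with $k$th block row $V_k$, and let $\dot Y$ be the derivative of $Y=Y_k$ along $V$. Choose a holomorphic basis $W(h)$ of the perturbed kernel with $W^*W(h)=1$. Its derivative is $\dot W=-Y^*(YY^*)^{-1}\dot YW$. The matrices $H_kW$ and $H_k(W(h)-W)$ are independent, and the other factor in \eqref{local} is holomorphic and nonzero near $h=0$. Therefore
\begin{equation}\label{hess}
\cK_k(V)=K_{\Sigma_k}(V_kW+M_k^0\dot W)+\sigma^2\sum_{i,j}K_{\Sigma_k}(e_ie_j^*\dot W).
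\end{equation}

\subsection{A high probability event}

Define
\begin{align*}
\cE_k&=\big\{\|M_k^0\|,\|B_{k-1}\|,\|C_{k+1}\|\le C,\ \ s_{\min}(Y_k)\ge c,\ \ R_*(\Sigma_k)\ge c\big\},\\
\cE_k'&=\cE_k\cap\big\{\|M_{k-1}\|,\|B_{k-2}\|\le C,\ \ S_{k-2}^*S_{k-2}+C_{k-1}^*C_{k-1}\ge c\big\}.
\end{align*}
Neither event depends on $H_k$. A block of an interval $J$ is \emph{inner} if its neighbors in $[1,n]$ belong to $J$.

\begin{proposition}\label{good}
There are $L,\delta_0,c,C>0$ with the following property. Let $|z|\le1-\kappa$ and $\max_j|z_j-z|\le\delta_0$. Let $T$ be admissible, and let $k$ be an inner block of an interval $J$ of length $L$ whose block rows have law $\zeta'$. Then $\cE_k'$ holds w.o.p., and for every entry $e$ of law $\zeta'$,
\begin{equation}\label{bad}
\Pi\big[|\chi(E_e)|^2;(\cE_k')^c\big]\le\ell^{-D}.
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{cond} gives the two singular value bounds. For $Y_k$ we use it with $S=S_{k-1}\oplus S_{k+1}^+$. The main task is the bound on $R_*$.

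\textbf{Step 1: the global potential.} Replace $\zeta'$ by $\xi+\sqrt u\,g$ with $u\in[t/2,t]$. Let $F_m(u)$ be the value of $F$ for $m$ blocks with all $z_j=z$. Write $\langle Y\rangle=\log\det(1+Y^*Y)$. The shear that maps the graph of $Y$ to the graph of $Y+Y'$ expands $\ell$-dimensional volumes by at most $\prod_i(1+s_i(Y'))$. Hence $\langle Y+Y'\rangle\le\langle Y\rangle+\langle Y'\rangle+C\ell$. With Lemma \ref{gin}(a), this gives
\[
\E\log|\det(A_j-z+Y)|^2=\langle Y\rangle+O(\ell)\qquad\text{for deterministic }Y.
\]
Since $\langle S^{-1}\rangle=\langle S\rangle-\log|\det S|^2$, we get $\E\langle S_j^{-1}\rangle\le C\ell$, and then $\E\langle C_jQ_j\rangle+\E\langle B_jQ_j^+\rangle\le C\ell$. Taking the Schur complement onto one block now yields two facts.

First, $F_{m+1+m'}=F_m+F_{m'}+O(\ell)$ for $m,m'\ge0$. Hence $|F_m/m-F_{m'}/m'|\le C\ell(1/m+1/m')$. Second, if deterministic matrices $Y^\pm$ are added to the first and last diagonal blocks of a chain of length $L$, then its expected log determinant is
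\begin{equation}\label{bdry}
F_{L-2}(u)+\langle Y^-\rangle+\langle Y^+\rangle+O(\ell),
\end{equation}
with a constant independent of $L$.

Next, replacing $\xi$ in one block row by a circular Gaussian of the same variance changes $F$ by $o(\ell)$. By \eqref{local} it suffices to compare $\E\Lambda(M_k^0W)$ for fixed $W$. Restricting the maximum to $R\ge\eta$ costs $O(\eta\ell)$. For such $R$, consider $\log\det(R+\Sigma_k^*\Sigma_k)$ as a function of $M_k^0$. It has variance $O(1)$ by the Poincar\'e inequality. Its third derivatives in a single entry are $O(1)$. Its holomorphic second derivatives in a single entry are minus the squares of the entries of $W(R+\Sigma_k^*\Sigma_k)^{-1}\Sigma_k^*$, so their absolute sum is $O(\ell)$. Interpolating between the two laws and integrating by parts therefore changes its mean by $O(\sqrt\ell)$. A finite grid in $R$ completes the comparison.

For Gaussian entries and $m=\ell$, the theorem of \cite{Han25} and the bound $\E\int|w|^2d\mu_T\le1$ give convergence of $F_m/(m\ell)$ in $L^1_{\rm loc}(d^2z)$. By Lemma \ref{gin}(a), changing one $z_j$ by $h$ changes $F$ by $O(\ell|h|+\log\ell)$. So the convergence is locally uniform. Altogether, uniformly in $m$ as $\ell\to\infty$,
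\begin{equation}\label{global}
\frac{F_m(u)}{m\ell}=U_{1-t+u}(z)+O(1/m)+o(1),\qquad
U_s(z)=\begin{cases}\log s+|z|^2/s-1,&|z|^2\le s,\\ \log|z|^2,&|z|^2>s.\end{cases}
\end{equation}

\textbf{Step 2: one inner block.} Condition on all entries outside $J\times J$. This amounts to adding matrices $Y^\pm$ as above. In Steps 2 and 3, $F$, $K$ and $\E$ are conditional. We have $U_1(z)-U_{1-t/2}(z)\ge c$. So for large $L$ and small $\delta_0$, \eqref{bdry} and \eqref{global} give $F(t)-F(t/2)\ge cL\ell$. Convexity in $\log u$ and the heat equation give
\[
\sum_{j,j'\in J}\nu_{jj'}=\frac{t\,\partial_tF}\ell\ge cL,\qquad\text{where }\ \nu_{jj'}=\frac{\sigma^2}\ell\sum_{e\text{ in block }(j,j')}K(E_e).
\]
By \eqref{hess} and Lemma \ref{gin}(b), every row sum of $\nu$ is at most $1+o(1)$. For inner $j$ it equals $\E R_*(\Sigma_j)/\tau+o(1)$. Thus some inner row sum is at least $c$.

\textbf{Step 3: all inner blocks.} Suppose the row sum at an inner block $j$ is bounded below. Changing one scalar row of $M$ changes either one row of $\Sigma_j$ or at most one dimension of $\ker Y_j$. So $\max(R_*(\Sigma_j),\eta)$ has bounded differences $O(1/\ell)$ in the $L\ell$ rows of $J$. Azuma's inequality gives $R_*(\Sigma_j)\ge c$ w.o.p.

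By Lemma \ref{cond}(a), w.o.p.\ $Q_j$ and $Q_j^+$ have at most $\eta\ell$ singular values above $C_\eta$. If $j+1$ is inner, the same holds for
\[
(Q_j^+)^{-1}=C_{j+1}^{-1}(A_{j+1}-z_{j+1}-B_{j+1}Q_{j+1}^+).
\]
The description of $\ker Y_j$ then gives $\|W^0\|_\HS^2\ge c\ell$ and $\|W^+\|_\HS^2\ge c\ell$. By Lemma \ref{gin}(c), $\nu_{jj}$ and $\nu_{j,j+1}$ are bounded below. In particular the column sum at $j+1$ is bounded below. The same argument for the transposed matrix bounds $\nu_{j+1,j+1}$ below, and hence the row sum at $j+1$. We can move to the left in the same way. After at most $L$ steps we reach $k$.

\textbf{Step 4: one entry varies.} As the entry $e$ varies, each Schur complement moves by multiples of a fixed rank one matrix $pq^*$, where $\|q\|=1$. Apply Lemma \ref{cond}(b) to $S(1-qq^*)$, which does not move. If $e$ lies in $B$, delete the column that contains it. The last condition in $\cE_k'$ is the transposed case. Also $R_*$ moves by $O(1/\ell)$. Thus w.o.p.\ $\cE_k'$ holds for all $|x|\le1$ at once, and \eqref{oneentry} gives \eqref{bad}.
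\end{proof}

\subsection{Gaussian variables that the determinant does not see}

Let $k\ge2$, and write $Q=Q_k$, $S=S_{k-1}$ and $H_k=[H^C,H^A,H^B]$. The two matrices
\[
(H^A-H^CQ)(1+Q^*Q)^{-1/2},\qquad\Gamma_k:=(H^C+H^AQ^*)(1+QQ^*)^{-1/2}
\]
are obtained from $[H^C,H^A]$ by a unitary rotation, and $S_k$ depends only on the first. Make this change of variables successively for $k=2,\dots,n$. Then the $\Gamma_k$ are independent Gaussian matrices, independent of all the other new variables. No $S_j$, $Q_j$ or $B_j$ depends on them, so neither does $\det M$. \emph{They therefore remain independent Gaussians under $\Pi$.} The matrices $\Gamma_j$ with $j\le k$ affect neither $\cE_k$ nor $(\adj M)_{kk}=\det M\cdot(S_k-B_kQ_k^+)^{-1}$.

Almost everywhere for $\Pi$, we have $\adj M=vu^*$ with null vectors satisfying $v_{k-1}=-Qv_k$ and $u_{k-1}^*=-u_k^*C_kS^{-1}$. Hence
\begin{equation}\label{transport}
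\chi_{k-1}(\Xi)=\chi_k(\cT_k\Xi),\qquad\cT_k\Xi:=C_kS^{-1}\Xi Q=\bar\cT_k\Xi+\Gamma_k\Xi^\sharp .
\end{equation}
Here $\Xi^\sharp=(1+QQ^*)^{-1/2}S^{-1}\Xi Q$, and the linear map $\bar\cT_k$ depends on no $\Gamma_j$.

\begin{lemma}\label{fresh}
If $\Xi$ is $\cF_{k-1}$-measurable, then on $\cE_k$,
\[
\Pi_k\big[|\chi_k(\Gamma_k\Xi^\sharp)|^2\big]\ge c\|\Xi^\sharp W^0\|_\HS^2\ge c'\,\Pi_k\big[|\chi_{k-1}(\Xi)|^2\big].
\]
\end{lemma}

\begin{proof}
The left side equals $\sigma^2\sum_{i,j}K_{\Sigma_k}(e_ie_j^*\Xi^\sharp W^0)$, so the first bound follows from Lemma \ref{gin}(c). Since $QW^0=-W^-$,
\[
\|\Xi^\sharp W^0\|_\HS=\|(SS^*+B_{k-1}B_{k-1}^*)^{-1/2}\Xi W^-\|_\HS .
\]
On $\cE_k$ we have $Y_kY_k^*\ge c^2$, and the off-diagonal blocks of $Y_kY_k^*$ are bounded. So this matrix dominates a constant multiple of its block diagonal part, whose first block is $SS^*+B_{k-1}B_{k-1}^*$. In our direction $\dot YW=(\Xi W^-,0)$. Hence $\|\dot W\|_\HS\le C\|\Xi^\sharp W^0\|_\HS$. Finally, \eqref{hess} bounds $\Pi_k[|\chi_{k-1}(\Xi)|^2]$ by $C\|\dot W\|_\HS^2$.
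\end{proof}

\subsection{Convergence of the mean density}

\begin{proposition}\label{dos}
For entries \eqref{refl}, $\sup_{|z|\le1-\kappa}|\pi\varrho(z)-1|\to0$ as $\min(n,\ell)\to\infty$ with $n\le\ell^3$.
\end{proposition}

\begin{proof}
Since $n\ge L$, Proposition \ref{good} applies to every block. With \eqref{hess} it gives $K(I_k)\le C\ell$. We first show that
\begin{equation}\label{expdecay}
|K(I_j,I_k)|\le C\ell e^{-c|j-k|}+\ell^{-D}.
\end{equation}
Fix $j$. Put $\Xi_j=1$, $\Xi_k=\bar\cT_k\Xi_{k-1}$ for $k>j$, and $a_k=\Pi[|\chi_k(\Xi_k)|^2]$. By \eqref{transport}, $\chi_k(\Xi_k)$ is the average of $\chi(I_j)$ over $\Gamma_{j+1},\dots,\Gamma_k$. These matrices do not affect $\chi(I_k)$, so $|K(I_j,I_k)|^2\le a_kK(I_k)$. The two terms in \eqref{transport} are orthogonal in $L^2(\Pi)$. Lemma \ref{fresh} therefore gives
\[
a_k\le(1-c)a_{k-1}+\Pi\big[|\chi_{k-1}(\Xi_{k-1})|^2;\cE_k^c\big].
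\]
By Jensen's inequality the last term is at most $\Pi[|\chi(I_j)|^2;\cE_k^c]$, which is at most $\ell^{-D}$ by \eqref{bad}. This proves \eqref{expdecay}.

Now give block $j$ the parameter $z+h$ and all other blocks the parameter $z$. Write $\omega(z,h)=K(I_k,I_j)/\ell$. For small $h$ we claim that
\begin{equation}\label{hcont}
|\omega(z,h)-\omega(z,0)|\le C|h|+o(1).
\end{equation}
Apply the polarized form of \eqref{hess} at block $j$. The matrices $W$ and $\dot W$ do not depend on $h$, while $M_j^0$ and $\Sigma_j$ move by at most $|h|$ in norm. Let $\cE_j$ be the event for $h=0$. On it, Lemma \ref{gin}(c) shows that $\cK_j(I_k,I_j)$ moves by at most
\[
(C|h|+o(1))\sqrt\ell\,\big(\sqrt\ell+\|\dot W\|_\HS\big),
\]
where $\dot W$ belongs to the direction $I_k$. The second term of \eqref{hess} gives $\E[\|\dot W\|_\HS^2;\cE_j]\le CK(I_k)\le C\ell$. The event $\cE_j^c$ contributes $O(\ell^{-D})$, by Cauchy--Schwarz and $\cK_j(I_j)\le\ell^C$. This proves \eqref{hcont}.

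Let $m(z,h)=\ell^{-1}\partial_{z_k}F$, so that $\partial_{\bar h}m=\omega$. As a function of $z_k$, $F/\ell$ has bounded oscillation and bounded Laplacian. So $m$ is bounded. By \eqref{expdecay}, $\partial_{\bar z}m$ is bounded too. Hence $m$ is uniformly $\frac12$-H\"older in $z$. Averaging \eqref{hcont} over $|h|<\eta$ and using Stokes' theorem gives
\[
\omega(z,0)=\frac1{2\pi i\eta^2}\oint_{|h|=\eta}m(z,h)\,dh+O(\eta)+o(1).
\]
Use this for $|j-k|\le d$, and \eqref{expdecay} for the other pairs. For any fixed $d$ and small $\eta$ we obtain
\[
|\varrho(z)-\varrho(w)|\le Cd\big(\eta+|z-w|^{1/2}/\eta\big)+Ce^{-cd}+o(1).
\]
Thus $\varrho$ is asymptotically equicontinuous. By \eqref{global} it converges to $1/\pi$ in the sense of distributions on the open unit disk, so it converges locally uniformly.
\end{proof}

\subsection{Localization}

For a chain of $m$ blocks put $\Theta_m=\|G^{[1,m]}_{1m}\|\,\|G^{[1,m]}_{m1}\|$.

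\begin{proposition}\label{locref}
Fix $\eta\in(0,1]$, and let $m=\lceil\ell^{1+\eta}\rceil$ and $|z|\le1-\kappa$. For entries \eqref{refl} and every $D$, w.o.p.\ $\Theta_m\le\ell^{-D}$.
\end{proposition}

\begin{proof}
Take $n=m+1$ and an entry $e$ of $A_1$. Put $\Xi_1=E_e$ and $\Xi_k=\cT_k\Xi_{k-1}$. These matrices have rank one. The sequence $Z_k=\Pi_{\cF_k}[|\chi(E_e)|^2]$, $k\le m$, is a nonnegative martingale with mean at most $C\ell$.

Fix all variables of $\cF_k$ except $\Gamma_k$. Since $\Xi_{k-1}^\sharp$ has rank one, \eqref{transport} gives $Z_k=\|\alpha+\sum_{i\le\ell}\gamma_i\beta_i\|^2$. Here the $\gamma_i$ are independent standard Gaussians, and $\alpha,\beta_i$ are fixed vectors in $L^2(\Pi_{\cF_k})$. Put $q=\sum_i\|\beta_i\|^2$. The variance of this quadratic polynomial is at least $\sum_i\|\beta_i\|^4\ge q^2/\ell$. By Gaussian hypercontractivity, its $L^1$ distance from any constant is at least $cq/\sqrt\ell$. Lemma \ref{fresh} gives
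\[
\E[q\mid\cF_{k-1}]\ge c(Z_{k-1}-b_k),\qquad b_k:=\Pi_{\cF_{k-1}}\big[|\chi(E_e)|^2;\cE_k^c\big],
\]
and $\E b_k\le\ell^{-D}$ by \eqref{bad}.

Any $Z\ge0$ with mean $a$ satisfies
\[
\sqrt a-\E\sqrt Z=\frac{\E(\sqrt Z-\sqrt a)^2}{2\sqrt a}\ge\frac{(\E|Z-a|)^2}{8a^{3/2}}.
\]
Apply this conditionally on $\cF_{k-1}$ when $Z_{k-1}\ge2b_k$, and use Jensen's inequality otherwise. We get $\E\sqrt{Z_k}\le(1-c/\ell)\E\sqrt{Z_{k-1}}+\ell^{-D}$. Hence $\E\sqrt{Z_m}\le\ell^{-D}$ for every $D$.

By Lemma \ref{fresh} at the last block and orthogonality in \eqref{transport}, $Z_m\ge c\,\E[\|\Xi_m^\sharp W^0\|_\HS^2;\cE_n\mid\cF_m]$. So $\|\Xi_m^\sharp W^0\|_\HS\le\ell^{-D}$ w.o.p. At the last block we may take $W^0=(1+Q_n^*Q_n)^{-1/2}$. Also $S_m^{-1}\Xi_mS_m^{-1}=G^{[1,m]}_{m1}E_eG^{[1,m]}_{1m}$. Therefore
\[
\|G^{[1,m]}_{m1}E_eG^{[1,m]}_{1m}\|_\HS\le\|B_m^{-1}\|(1+\|Q_n\|^2)\,\|\Xi_m^\sharp W^0\|_\HS .
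\]
Use \eqref{apriori} and sum over $e$.
\end{proof}

\subsection{Martingale increments}

Let $\cN$ be the number of eigenvalues in $\DD(z_0,r)$.

\begin{proposition}\label{incr}
Let $T$ be admissible, let $r\le C\ell^{-1/3}$, and fix $p\ge2$.
\begin{enumerate}
\item[(a)] If block row $k$ has law $\zeta'$, then $\|X(z)-a\|_{L^p}\le C\log\ell$ for a function $a$ of the other block rows.
\item[(b)] Let $k\le n-L$, and let all block rows from $k$ on have law $\zeta'$. Put $\Phi=\E[\cL\mid\cF_k]$, and let $a$ be its conditional median given $\cF_{k-1}$. Then $\|\Phi-a\|_{L^p}^2\le C\ell^{-1}\|\cN\|_{L^{p/2}}+\ell^{-D}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{local}, Lemma \ref{gin}(a), and the Poincar\'e inequality applied to $\Lambda(M_k^0W)$.

For (b), let $V$ be supported in block row $k$, with $\|V\|_\HS=1$. Let $(v_k,v_{k+1},v_{k+2})\in\ker Y_{k+1}$ and put $v_{k-1}=-Q_kv_k$. Then $\dot Y$ maps this kernel vector to $(V_k(v_{k-1},v_k,v_{k+1}),0)$. Moreover
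\[
S_{k-1}v_{k-1}=-B_{k-1}v_k,\qquad C_kv_{k-1}=-(A_k-z)v_k-B_kv_{k+1}.
\]
On $\cE_{k+1}'$ it follows that $\|v_{k-1}\|\le C\|(v_k,v_{k+1})\|$. So $\|\dot W\|_\HS\le C$, and $\cK_{k+1}(V)\le C$ by \eqref{hess}. Write $K_{\cF_k}$ for the Hessian given $\cF_k$. We conclude that
\[
K_{\cF_k}(V)\le C+b(z),\qquad b(z):=\sum_{e\text{ in block row }k}\Pi_{\cF_k}\big[|\chi(E_e)|^2;(\cE_{k+1}')^c\big],
\]
and $\E b(z)\le\ell^{-D}$. Differentiate \eqref{girko} along $V$ and integrate by parts once in $z$. Cauchy--Schwarz gives
\[
|\partial_V\Phi|^2\le C\Big(\int|\nabla f|\,|K_{\cF_k}(V,I)|\Big)^2\le C\int|\nabla f|^2K_{\cF_k}(V)\int_{\DD(z_0,r)}K_{\cF_k}(I).
\]
The last integral is $\pi\E[\cN\mid\cF_k]$, and $\int|\nabla f|^2\le C$. So the gradient in $M_k$ satisfies $\|\nabla\Phi\|^2\le C\E[\cN\mid\cF_k]+b'$, where $\E b'\le\ell^{-D}$. The Poincar\'e inequality for $(\Phi-a)_\pm^{p/2}$, conditionally on $\cF_{k-1}$, gives
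\[
\E|\Phi-a|^p\le C\ell^{-1}\E\big[|\Phi-a|^{p-2}\|\nabla\Phi\|^2\big].
\]
Since $|\Phi-a|\le CN$, H\"older's inequality finishes the proof.
\end{proof}

\section{Removal of the Gaussian component}\label{sec:comp}

For every integer $\mathfrak m\ge2$ there is a variable \eqref{refl} whose mixed moments agree with those of $\zeta$ up to order $\mathfrak m$. Indeed, no nonzero polynomial in $\zeta,\bar\zeta$ vanishes almost surely. So the moment vector of $\zeta$ lies in the interior of the convex hull of the moment vectors of point masses. Formally deconvolving a Gaussian of small variance $2t$ keeps it in this hull, and this produces a finitely supported $\xi_0$. From now on $\zeta'$ is chosen in this way.

\subsection{Structure of kernel vectors}

Fix a scalar row $i$ in block row $k$, and let $\loc$ be the set of indices in blocks $k-1,k,k+1$. Call $z$ \emph{large} if $|z|\ge\frac12\ell^{-1/4}$ and \emph{small} if $|z|\le2\ell^{-1/4}$. A disk of radius $O(\ell^{-1/3})$ consists only of large points or only of small points. Put $\loc'=\loc\setminus\{i\}$ in the large case and $\loc'=\loc$ in the small case. We write $x_{[j]}$ for block $j$ of a vector $x$.

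\begin{lemma}\label{flat}
Let $T$ be admissible, with $n$ arbitrary, and let $|z|\le1$. Let $\Omega$ consist of $i$ and at most two indices outside $\loc$. W.o.p., every $x$ with $(Mx)_j=0$ for all $j\notin\Omega$ satisfies
\[
\|x_\loc\|\le C\|x_{\loc'}\|,\qquad\max_{j\in\loc'}|x_j|\le\ell^{-1/5}\|x_{\loc'}\|.
\]
\end{lemma}

\begin{proof}
For each block $j$, w.o.p.\ all such $x$ satisfy
\begin{equation}\label{adjacent}
\|x_{[j\mp1]}\|\le C\big(\|x_{[j]}\|+\|x_{[j\pm1]}\|\big).
\end{equation}
Indeed, $S_{j-1}x_{[j-1]}+B_{j-1}x_{[j]}$ lies in a space of dimension at most three that is determined by the block rows before $j$. The equations of block row $j$ control all but three coordinates of $C_jx_{[j-1]}$. Now apply the transpose of Lemma \ref{cond}(b). The other sign is symmetric.

Column $i$ of $A_k$ without its diagonal entry has norm at least $\frac12$ w.o.p. The equations of block row $k$ then give $|x_i|\le C\|x_{\loc\setminus\{i\}}\|$, which proves the first bound.

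Let $z$ be large and $j\in\loc'$. If we also drop equation $j$, we get a space of dimension at most four that contains $x$ and is independent of row $j$. Hence w.o.p.\ $|zx_j|=|(Tx)_j|$ is at most $\ell^{-1/2+1/30}$ times the norm of $x$ on the support of row $j$. By \eqref{adjacent} that norm is at most $C\|x_\loc\|$. This proves the second bound.

Let $z$ be small and $j\in\loc$. Take a set $J\ni j$ of $m=\lceil\ell^{1/30}\rceil$ indices in the same block. Delete the rows in $\Omega$, and consider the left kernel of the columns outside $J$. It has dimension at least $m-3$. Since $M$ is invertible, its restriction to the three block rows that support the columns $J$ is injective. Let the columns of $U$ be $m-3$ vectors of this kernel that are orthonormal on those block rows. We can choose $U$ independently of the columns $J$.

Let $c_{j'}$ be the image of column $j'$ of $M$ under $U^*$. Then $\sum_{j'\in J}x_{j'}c_{j'}=0$. Standard moment bounds for quadratic forms give, w.o.p., $\|c_j\|\ge c\sqrt{m/\ell}$ and $\|c_{j'}\|\le C\sqrt{m/\ell}+|z|$. These bounds hold simultaneously for $\asymp\ell/m$ disjoint choices of $J\setminus\{j\}$. For one of these choices, $\|x_{J\setminus\{j\}}\|\le C\sqrt{m/\ell}\,\|x_\loc\|$. Therefore $|x_j|\le Cm(\ell^{-1/2}+|z|)\|x_\loc\|\le\ell^{-1/5}\|x_\loc\|$.
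\end{proof}

\subsection{Replacing one row}

Call vectors $x^1,\dots,x^p\in\CC^\loc$ a \emph{flat system} if they have bounded norms, and their restrictions to $\loc'$ have coordinates $O(\ell^{-1/5})$ and Gram matrix at least $c$. For $\theta\in\CC^p$ put $\theta_{(j)}=\sum_a\theta_a\overline{x_j^a}$. Then
\[
\sum_{j\in\loc'}\min(|\theta_{(j)}|^2,1)\ge c\min(|\theta|^2,\ell^{2/5}),
\]
and this remains true after boundedly many indices are deleted. By Cauchy--Binet there are two disjoint sets of $p$ indices on which $(x_j^a)$ has determinant at least $\ell^{-C}$ in modulus. By Cauchy--Schwarz and \eqref{char}, the product of $|\widehat\zeta(\theta_{(j)})|$ over these indices has integral at most $\ell^C$. Bounding the other factors pointwise gives
\begin{equation}\label{fourier}
\int_{|\theta|\ge\ell^{1/50}}\prod_{j\in\loc'}|\widehat\zeta(\theta_{(j)})|\,d\theta\le e^{-\ell^{1/30}}.
\end{equation}
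This holds for both laws, and also if one factor is omitted.

\begin{lemma}\label{swap}
Let $x^1,\dots,x^p$ be a deterministic flat system, and let $z_1,\dots,z_p\in\DD(0,1)$ be all large or all small. Put $y_a=\sqrt{3\ell}\,(M(z_a)x^a)_i$. Let $\Psi(y)$ be a monomial of fixed degree in the $\log|y_a|$. If the $z_a$ are equal, $\Psi$ may instead be any measurable function with $|\Psi|\le1$ and $\Psi(\lambda y)=\Psi(y)$ for $\lambda\ne0$. Then changing the law of row $i$ from $\zeta$ to $\zeta'$ changes $\E\Psi(y)$ by $O(\ell^{C-\mathfrak m/6})$.
\end{lemma}

\begin{proof}
First replace the entries in $\loc'$, and consider $w_a=\sqrt{3\ell}\sum_{j\in\loc'}T_{ij}x_j^a$. For $|\theta|\le\ell^{1/50}$, Taylor expansion shows that the two characteristic functions of $w$ differ by $O(\ell\cdot\ell^{(1/50-1/5)(\mathfrak m+1)})$. With \eqref{fourier}, the two densities of $w$ differ uniformly by $O(\ell^{C-\mathfrak m/6})$. The integral of $|\Psi|$ over $\|w\|\le\ell$ is at most $\ell^C$, and the rest is negligible by the moment assumptions. This settles the small case.

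In the large case it remains to replace $s=T_{ii}$. Write
\[
y_a=\lambda_a^{-1}\big(\lambda_aw_a-\sqrt{3\ell}\,z_ax_i^a\big),\qquad\lambda_a=(1-s/z_a)^{-1}.
\]
The prefactor $\lambda_a^{-1}$ enters $\Psi$ smoothly or not at all. The vector $w$ now has a Gaussian component whose covariance is bounded below. So we can let all other derivatives in $s$ fall on the density of $(\lambda_aw_a)_a$. For $|s|\le\ell^{-1/3}$, the derivatives of order $q$ of $\E[\Psi\mid s]$ are therefore $O(\ell^{C+q/4})$. Taylor expansion in $s$ to order $\mathfrak m$ gives an error $O(\ell^{C-\mathfrak m/4})$.
\end{proof}

\subsection{Short chains}

\begin{proof}[Proof of Theorem \ref{short}]
We may assume that $p$ is a power of two. Let $T^{(j)}$ have law $\zeta$ in the block rows up to $j$ and law $\zeta'$ in the others. We prove the theorem for all $T^{(j)}$ together. Take $D$ large in terms of $A$ and $p$, and then take $\mathfrak m$ large.

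As a function of row $i$, $X(z)$ equals $\log|y|^2$ plus a term that does not depend on this row. Here $y$ is formed from the kernel vector of the other rows, normalized on $\loc'$. This vector is flat w.o.p.\ by Lemma \ref{flat}, and all the logarithms involved have polynomially bounded moments. Replacing the rows one at a time by Lemma \ref{swap}, and using \eqref{girko} and $0\le\cL\le CN$, we get
\begin{equation}\label{future}
\big\|\E[\cL(T^{(j)})\mid\cF_k]-\E[\cL(T^{(k)})\mid\cF_k]\big\|_{L^p}\le\ell^{-D},\qquad k\le j .
\end{equation}
Here $\cF_k$ is generated by the first $k$ block rows. The case $k=0$ and Proposition \ref{dos} give the assertion on the mean.

Let $d_k$ be the martingale differences of $\cL(T^{(j)})$. The same row replacement, applied to $\E(X(z)-a)^p$, extends Proposition \ref{incr}(a) to a block row of law $\zeta$. Hence $\|d_k\|_{L^p}\le C\log\ell$ for every $k$. We use this for the last $L$ blocks. For $k\le n-L$ we claim that
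\begin{equation}\label{dk}
\|d_k\|_{L^p}^2\le C\ell^{-1}\mu_{p/2}(r)+\ell^{-D},\qquad\mu_p(r):=\max_j\|\cN(T^{(j)})\|_{L^p}.
\end{equation}
For $k>j$ this follows from Proposition \ref{incr}(b). For $k\le j$, take $\Phi$ and $a$ from that proposition applied to $T^{(k-1)}$, and regard $\Phi$ as a function of the first $k$ block rows. By \eqref{future}, it suffices to show that $\E(\Phi-a)^p$ changes negligibly when block row $k$ is given the law $\zeta$.

Expand this power using \eqref{girko}. We obtain products of at most $p$ log determinants, at points $z_b$, of matrices that share the first $k$ block rows and have independent later rows. For row $i$ in block $k$, let $x^b$ be the corresponding normalized kernel vectors. To apply Lemma \ref{swap} we need their Gram matrix to be bounded below w.o.p. It is enough to show that each $x^b_\loc$ has distance at least $c$ from the span $\mathcal V$ of $e_i$ and the other vectors.

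Write $x=x^b$. By \eqref{adjacent}, $\|(x_{[k]},x_{[k+1]})\|\ge c$. Also
\[
[\,C_{k+1},\ A_{k+1}-z_b-B_{k+1}Q_{k+1}^+\,]\,(x_{[k]},x_{[k+1]})=0 .
\]
Condition on everything except the blocks $C_{k+1},A_{k+1}$ of the $b$th matrix. Then $\mathcal V$ is fixed. By Lemma \ref{cond}(a), w.o.p.\ there is a fixed projection $P$ of rank at least $\ell/2$ with $\|PB_{k+1}Q_{k+1}^+\|\le C$. Multiply the matrix in the last display by $P$. By \eqref{smallball} and a net of bounded size, w.o.p.\ the product is bounded, and is bounded below on the projection of $\mathcal V$ to blocks $k,k+1$. This gives the required distance and proves \eqref{dk}.

Burkholder's inequality now gives
\begin{equation}\label{burk}
\|\cL-\E\cL\|_{L^p}\le C\log\ell+C\big((n/\ell)\,\mu_{p/2}(r)\big)^{1/2}.
\end{equation}
The count $\cN$ is dominated by a statistic $\cL$ at scale $2r$. So $\mu_1(r)\le CNr^2$, and induction over powers of two in \eqref{burk} gives $\mu_p(r)\le C(Nr^2+n/\ell+\log\ell)$. Insert this in \eqref{burk} and note that $(n/\ell)Nr^2=(nr)^2$.
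\end{proof}

\subsection{Decay of the Green function}

\begin{proof}[Proof of Proposition \ref{decay}]
First, $\E\Theta_m^{1/2}\le\ell^C$ for every $m$. To see this, consider an entry of $G_{1m}$ times an entry of $G_{m1}$. It equals an entry of $G_{11}$ times an entry of $G_{mm}$, minus a $2\times2$ minor of $G$. By Jacobi's identity, the minor is an entry of $G_{11}$ times an entry in the last diagonal block of the inverse of a minor of $M$. Each of these four factors has the form $1/(a-y)$ used for \eqref{apriori}.

Let $m_0=\lceil\ell^{1+\eta}\rceil+4$. Suppose that the block rows $3,\dots,m_0-2$ have law $\zeta'$. Proposition \ref{locref}, \eqref{factor} and \eqref{apriori} then give $\Theta_{m_0}\le\ell^{-D}$ w.o.p. We change these rows back to $\zeta$ one at a time.

Consider a product of two scalar entries of $G$, in columns $b$ and $b'$ of the two end blocks. These columns lie in the space of Lemma \ref{flat} with $\Omega=\{i,b,b'\}$. They depend on row $i$ only through its restriction to this space, and they are unchanged when row $i$ is multiplied by a scalar. A basis of the space that is orthonormal on $\loc'$ is flat w.o.p. So Lemma \ref{swap} applies to the indicator that the product exceeds $\ell^{-D}$ in modulus. Since $\mathfrak m$ is arbitrary, $\Theta_{m_0}\le\ell^{-D}$ holds w.o.p.\ for the law $\zeta$, for every $D$.

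Put $g_m=\E\Theta_m^{1/4}$. We have shown that $g_m\le\ell^C$ for all $m$ and $g_{m_0}\le\ell^{-D}$. By \eqref{factor}, for $1<k<m$,
\[
G^{[1,m]}_{1m}=G^{[1,k-1]}_{1,k-1}B_{k-1}G^{[1,m]}_{kk}B_kG^{[k+1,m]}_{k+1,m}.
\]
Integrating first over $A_k$ with \eqref{apriori} gives $g_{m+1+m'}\le\ell^Cg_mg_{m'}$. Iteration yields $g_m\le\ell^Ce^{-cm/\ell^{1+\eta}}$.

In the general case, \eqref{factor} writes $G^I_{aj}$ and $G^{I'}_{j'a'}$ in terms of the two corners of the Green function of one interval of length $|a-j|-O(1)$. The remaining factors are boundedly many blocks of $T$ and diagonal blocks of Green functions. H\"older's inequality and \eqref{apriori} finish the proof.
\end{proof}

\subsection{Regularity of the mean density}

\begin{proof}[Proof of Proposition \ref{regular}]
In the sense of distributions, $\pi N\varrho=-\sum_i\partial_{\bar z}\E(M^{-1})_{ii}$, where the sum runs over scalar indices. So we fix a row $i$ in block $k$. Let $v=v(z)$ be the restriction to $\loc$ of the kernel vector of the other rows. We view it as a holomorphic curve in projective space, and we measure its derivatives in the Fubini--Study metric. Define $v^I$ in the same way for an interval $I$ containing blocks $k-1,k,k+1$. The point $v^I$ is represented by $(G^Ie_i)_\loc$, which has norm at least $1/\|M_k\|$.

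As one diagonal entry $T_{jj}$ varies, $v^I$ is constant or traces a projective line, which has area $\pi$. Since $T_{jj}$ has density at most $C\ell$, the derivative in this entry satisfies $\E\|\partial_jv^I\|^2\le C\ell$. The derivative of $G^Ie_i$ is $-G^Ie_je_j^*G^Ie_i$. By Proposition \ref{decay}, a fractional moment of $\|\partial_jv^I\|$ is at most $\ell^Ce^{-cd/\ell^2}$ if $j$ is $d$ blocks away from $k$. Interpolating and summing over $j$, we obtain for the derivative in $z$
\begin{equation}\label{speed}
\big\|\,\|(v^I)'\|\,\big\|_{L^2}\le\ell^C|I|,\qquad\big\|\,\|v'\|\,\big\|_{L^{3/2}}\le\ell^C .
\end{equation}

Let $g$ be a standard Gaussian vector in $\CC^\loc$, put $y=(Mv)_i$, and define
\[
\psi_\alpha(v,z)=\E\frac{v_i}{y+\alpha\,g\cdot v},\qquad0<\alpha\le1 .
\]
The expectation is over row $i$ and $g$ only. This is a function on projective space times the unit disk, with $C^2$ norm at most $(\ell/\alpha)^C$. As $\alpha\to0$, $\E\psi_\alpha(v(z),z)$ converges boundedly to $\E(M^{-1})_{ii}$. Choose representatives with $\|v\|=1$ and $v'\perp v$ at the given point. If $\gamma_\alpha$ is the Gaussian density of variance $\alpha^2$, then
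\begin{equation}\label{dbar}
\partial_{\bar z}\big[\psi_\alpha(v(z),z)\big]=\pi v_i\,\E\big[\gamma_\alpha(y)\overline{y'}\big],\qquad y'=(Mv')_i-v_i .
\end{equation}

This is always at most $\ell^C(1+\|v'\|)$ in modulus, uniformly in $\alpha$. Indeed, pick $j$ with $|v_j|^2\ge1/(3\ell)$. Then $y'-(v_j'/v_j)y$ does not involve $T_{ij}$, and $y$ has density at most $C\ell^2$ given the other entries.

Now suppose that $v$ satisfies the conclusion of Lemma \ref{flat}. Expand $y'$ in the entries of row $i$, and use Fourier inversion with \eqref{fourier}. For $\alpha'\le\alpha$, the two values of \eqref{dbar} differ by at most
\[
\ell^C\big(\alpha^2+e^{-\ell^{1/30}}\big)(1+\|v'\|).
\]
The exceptional event of Lemma \ref{flat} is handled by H\"older's inequality and \eqref{speed}. Fix $\alpha=\ell^{-C_1}$ with $C_1$ large, and let $\alpha'\to0$. We find
\[
\big|\partial_{\bar z}\E(M^{-1})_{ii}-\partial_{\bar z}\E\psi_\alpha(v(z),z)\big|\le1/\ell .
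\]

It remains to show that $\E\psi_\alpha(v(z),z)$ has $C^{1,1/2}$ norm at most $\ell^C$. Let $u_d(z)=\E\psi_\alpha(v^I(z),z)$ for $I=[k-d,k+d]\cap[1,n]$, $d\ge1$. Since $v^I$ is holomorphic, $\Delta u_d$ involves only its first derivative. So \eqref{speed} gives $|\Delta u_d|\le\ell^Cd^2$. The resolvent identity and Proposition \ref{decay} give $|u_{d+1}-u_d|\le\ell^Ce^{-cd/\ell^2}$. Apply the interior estimate
\[
\|u\|_{C^{1,1/2}}\le C\|u\|_\infty^{1/4}\big(\|u\|_\infty+\|\Delta u\|_\infty\big)^{3/4}
\]
to $u_1$ and to each difference $u_{d+1}-u_d$, on a slightly smaller disk. The sum over $d$ is at most $\ell^C$, uniformly in $n$. Averaging over $i$ completes the proof.
\end{proof}

\end{document}
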